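# Serving Delayed Requests with $k$ Servers Via Randomized Winnowing

Claude

*Autonomous unpublished manuscript*

**Abstract**

We study the $k$-server problem with delay. Requests appear over time at the points of an $n$-point metric space, each with a nondecreasing function that prices its waiting time, and $k$ servers must visit them. The cost is the distance traveled plus the total waiting cost. Azar, Ganesh, Ge and Panigrahi gave an $O(k\log^5 n)$-competitive algorithm and asked whether the dependence on $k$ can be made logarithmic. Polylogarithmic ratios have since been found for deadlines and for weighted stars, but not for arbitrary delay functions on general metrics. We answer the question with a randomized $O(\log k\log^3 n)$-competitive algorithm. It works for all delay functions and all metrics, and its ratio does not depend on the aspect ratio. The algorithm resembles the randomized winnowing scheme of Berman and DasGupta for online set multicover.

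## 1 Introduction

The $k$-server problem with delay (abbreviated **SD**$_k$) is the following. We are given a finite metric space and the initial positions of $k$ servers. Request $i$ arrives at time $a_i$ at a point $q_i$, and its *delay function* $f_i:[a_i,\infty)\to[0,\infty]$ is revealed on arrival. The function is nondecreasing and left-continuous, with $f_i(a_i)=0$ and $f_i(t)\to\infty$. Servers move instantaneously, and requests with equal arrival times are revealed together. A request is served at the first time $t\ge a_i$ at which a server is at $q_i$, and it then costs $f_i(t)$. We minimize the sum of these costs and of the distance traveled. A *deadline* is a delay function that jumps from $0$ to $\infty$.

A randomized algorithm is $\rho$-*competitive* if, on every finite input fixed in advance, its expected cost is at most $\rho\cdot\mathrm{OPT}+C$. Here OPT is the optimal offline cost, and $C$ depends only on the metric and on $k$.

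Throughout the paper:

- $n\ge2$ is the number of points;
- $\Delta$ is the aspect ratio, the largest distance divided by the smallest;
- $[t]_+=\max\{t,0\}$;
- $\log k$ stands for $\log_2(2k)$ in asymptotic bounds.

### 1.1 Motivations and applications

The problem joins two decisions that are usually studied separately: where to keep scarce resources, and how long to wait for other work that can share a trip. A fleet of repair crews faces both, since a crew can stay at a busy site or collect several calls in one tour. On a weighted star the problem is weighted caching in which page requests may wait at a price [14]. When all deadlines are immediate, it is the classical $k$-server problem.

### 1.2 Summary of prior work

Azar *et al.* [2] introduced **SD**$_k$ and proved a ratio of $O(k\log^5 n)$. They obtained $O(\log k)$ on uniform metrics, and left a logarithmic dependence on $k$ open for general metrics. Later progress concerns three special cases.

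- *One server.* The ratio was improved to $O(\log^2 n)$ in [3] and to $O(\log n)$ in [18].
- *Weighted stars.* Gupta, Kumar and Panigrahi [14] proved $O(\log k\log n)$. Naor and Tsachor [16] and Born, Disser and Thelen [7] recently proved the optimal $O(\log k)$.
- *Deadlines.* Gupta, Kumar and Panigrahi [15] proved $\mathrm{poly}\log(n\Delta)$ on general metrics.

For arbitrary delay functions on general metrics, the bounds that we found in the literature are at least linear in $k$.

Without delay, polylogarithmic ratios were obtained in [4, 9], and a recent preprint [17] gives $O(\log^2k)$ on every metric. The lower bounds $\Omega(\log k)$ for paging [13] and $\Omega(\log^2 k)$ for certain metrics [8] also apply to **SD**$_k$.

### 1.3 Summary of our results and techniques

Our main result is an $O(\log k\log^3 n)$-competitive algorithm for **SD**$_k$. It has three parts.

- A deterministic filter turns waiting costs into *hints* of the form "keep a server in this subtree or pay $s$". An offline solution can deal with the hints at little more than its own cost.
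- Each hint causes one winnowing step, and the servers follow the result at random. The step need not satisfy the hint.
- Greedy round trips serve what the servers miss. Their cost is charged to the movement and penalties caused by the hints.

The proof is self-contained apart from the tree embedding of [12]. We do not claim that the power of $\log n$ is optimal, or that the algorithm runs in polynomial time.

### 1.4 Comparison with previous work

The plan of the algorithm resembles that of Berman and DasGupta [6]. They change a vector of guiding numbers by one multiplicative step with an additive offset, scaled by the price of a greedy repair. They then select sets at random according to the increments, repair any deficit greedily, and charge the repair to accounts. We have a similar division of work. The bounded step is essential here, because forcing a server to every hint can cost far more than OPT.

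Our polytope, divergence, depth potential and rounding function are those of Bubeck *et al.* [9]. We take discrete steps as in Buchbinder *et al.* [11]. The appendix is a variant of the rounding of Bansal *et al.* [4].

Replacing delay by time windows with penalties is from [14]. Spending a budget on the most urgent requests is standard in multi-level aggregation [10, 3], where a ratio linear in the depth is now known for general delays [1]. The nested schedule of Section 3.5 resembles the offline argument of [5]. For stars, [14, 16] separate the cache contents from the service of waiting requests, and [7] uses mirror descent.

The new ingredients are the filter, the analysis of winnowing for subtree hints, and the charging of repairs to a moving set of servers.

## 2 A Winnowing Algorithm on Trees

A *halving tree* is a rooted tree in which every node $u$ has a weight $w_u\ge1$ that is a power of two, and every child of $u$ has weight $w_u/2$. The edge above a non-root node $u$ has length $w_u$. The points of the metric are the leaves. We write $r$ for the root and $T_u$ for the subtree of $u$. Every node of $T_u$ is within distance $w_u$ of $u$.

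Each internal node may designate one non-leaf child as *heavy*. All other non-root nodes are *light*. Let $\ell_u$ be the number of light nodes on the path from $r$ to $u$, including $u$, and let $h=\max_u\ell_u\ge1$.

We let our servers stop at internal nodes. A real server can instead remain at the last leaf visited, at no greater cost.

**Tickets.** Fix a power of two $L$ that is at least twice the diameter of the tree. Number the requests $1,2,\dots$ in order of arrival. When request $i$ arrives, put $\eta=2^{-i}$ and split every unexpired ticket into two halves, which inherit its other attributes. Then release $L/\eta$ tickets of size $\eta$ at $q_i$. The $j$-th of them expires at time
$$\sup\{t\ge a_i: f_i(t)\le(j-1)\eta\}.$$
All unexpired tickets therefore have the same size.

If request $i$ is served at time $t$, the tickets of $i$ that expire before $t$ are *missed*. By left-continuity, their total size lies between
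$$\min\{f_i(t),L\}\quad\text{and}\quad f_i(t)+2^{-i}. \tag{1}$$

Unexpired tickets are kept in a queue sorted by expiry time. Halves stay adjacent, and the relative order of existing tickets never changes. The expiry of one ticket is a *round*. Rounds at time $t$ follow the arrivals at time $t$, and rounds are numbered $1,2,\dots$. A ticket is *open* from its release until the algorithm closes it, which happens no later than its round.

**Guiding numbers.** Let $N_u$ be $k$ times the number of leaves in $T_u$. We keep a number $x_{u,i}$ for each node $u$ and each $1\le i\le N_u$. Informally, it is the probability that $T_u$ contains fewer than $i$ servers.

Let $P$ be the set of vectors with $x_{r,i}=\mathbf 1[i>k]$ that satisfy
$$\sum_{i\le|S|}x_{u,i}\le\sum_{(c,j)\in S}x_{c,j} \tag{2}$$
for every internal node $u$ and every set $S$ of coordinates of its children. Taking $|S|=1$ shows that vectors in $P$ are nonnegative.

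A configuration with $n_u$ servers in each $T_u$ has the vector $y_{u,i}=\mathbf 1[i>n_u]$. This vector lies in $P$, since the right side of (2) is at least $[|S|-n_u]_+$. Initially $x$ is the vector of the starting configuration. Put $\delta=1/(2k+1)$ and
$$D(y\|x)=\sum_{u\ne r}w_u\sum_i\Big((y_{u,i}+\delta)\ln\frac{y_{u,i}+\delta}{x_{u,i}+\delta}-y_{u,i}+x_{u,i}\Big).$$
Every term of this sum is nonnegative.

**The algorithm.** Each non-root node $u$ has two counters, $count(u)$ and $account(u)$, both initially zero. Its time is divided into *phases*, the first of which begins before any arrival. The node is *empty* if $T_u$ contains no server, and *occupied* otherwise. Fig. 1 gives the algorithm.

```
F1  procedure Pay(g, u)
F2     close g;  account(u) ← account(u) + size(g)
F3     if account(u) = w_u:  account(u) ← 0;  Visit(u)

F4  procedure Visit(u)
F5     if u is a leaf:  close all open tickets at u;  return
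F6     budget ← w_u
F7     while budget > 0 and T_u contains an open ticket
F8        g ← the open ticket of T_u that is first in the queue
F9        budget ← budget − size(g)
F10       Pay(g, first light node below u on the path to the leaf of g)

// round of a ticket g of size s at leaf q //
A1  New ← the non-root nodes on the path from r to q
          whose current phase began before g was released
A2  if New ≠ ∅:  v ← the lowest node of New           // hint (v, s) //
A3     x ← the minimizer over x' ∈ P of
            D(x'‖x) + s·[x'_{v,1} − δ]_+              // winnowing //
A4     move the servers as in Lemma 6                 // randomized //
A5  if g is open
A6     if q is occupied:  close g
A7     else:  Pay(g, highest empty node on the path to q)   // greedy //
A8            make one round trip through all leaves visited in A7
A9  if g is the last ticket of an unserved request:  make a round trip to q
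A10 for u ∈ New:  count(u) ← count(u) + s
A11    if count(u) = w_u:  count(u) ← 0;  begin a new phase of u
```

Figure 1: Algorithm **A-Delay**

The current ticket size divides all weights, counters and budgets, so none of the thresholds is overshot. Round trips return the server to where it started. Whether a node is empty *in a round* always refers to the positions after line A4.

### 2.1 A guided tour

This sketch is only for orientation.

If a node $v$ stays empty for a whole phase, the algorithm pays penalties $w_v$ on hints. That is enough for one trip into $T_v$. A ticket that is released and expires within one phase of $v$ produces a hint inside $T_v$. Any other ticket sees a phase end while it waits. Consequently, in hindsight, there is a schedule of trips that serves all unpenalized tickets and whose cost is bounded by the movement and the penalties.

The algorithm does not know this schedule. Suppose it has to return to $T_v$ before the schedule does, for a ticket that was already waiting during its previous visit. That visit spent $w_v$ on more urgent tickets, so the new cost can be passed down to them. Passing costs down ends at the trips of the schedule, and each trip is charged once.

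## 3 Analysis of Algorithm A-Delay

**Theorem 1** *On a halving tree, Algorithm* **A-Delay** *is $O(h^2\log k)$-competitive.*

**Corollary 2**
(a) *On every $n$-point metric,* **SD**$_k$ *has a randomized $O(\log k\log^3n)$-competitive algorithm.*
(b) *On weighted stars the ratio is $O(\log k)$, which recovers the bound of* [7, 16].

**Proof.** (a) Scale distances and delay costs by a common factor if necessary. By [12], every $n$-point metric $d$ has a distribution over halving trees $T$, with the points as leaves, such that $d\le d_T$ always and $\mathsf E[d_T(p,q)]\le O(\log n)\,d(p,q)$ for all $p,q$.

Sample $T$. At each node with a non-leaf child, make heavy a non-leaf child with the most leaves. A light non-leaf child then has at most half the leaves of its parent, so $h\le1+\log_2n$. The expected optimum on $T$ is $O(\log n)\cdot\mathrm{OPT}$, and our moves cost no more in $d$ than in $T$.

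(b) Round the edge lengths of the star to powers of two. Take a path consisting of the root and heavy nodes, and attach a point of length $2^j$ to the path node of weight $2^{j+1}$. Distances change by a constant factor, and $h=1$. ❑

The rest of this section proves Theorem 1.

### 3.1 The overall scheme

We use the following quantities.

| | |
|---|---|
| Mov | the distance traveled in line A4 |
| Pen | the total size $s$ of the hints $(v,s)$ for which $v$ is empty in that round |
| Paid | the total size of the tickets passed to Pay |
| Forced | the part of Paid that comes directly from line A7 |

Sections 3.2 and 3.3 bound $\mathsf E[\mathrm{Mov}]$ and $\mathsf E[\mathrm{Pen}]$ in terms of OPT. Section 3.4 bounds the total cost in terms of Mov and Forced. Sections 3.5 and 3.6 bound Forced in terms of Mov and Pen, for every outcome of the random choices.

Lines A1–A3, A10 and A11 never look at the servers. Thus the hints and the vectors $x$ are determined by the input.

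### 3.2 The role of the phases

Fix an optimal offline solution, and place its moves at time $t$ after the arrivals and before the rounds at time $t$. Let $\mathrm{Mov}^*$ be its movement. Let $\mathrm{Pen}^*$ be the total size of the hints $(v,s)$ for which it has no server in $T_v$ in that round.

**Lemma 3** $\mathrm{Pen}^*\le\mathrm{OPT}+1$.

**Proof.** Each ticket produces at most one hint. By (1), the tickets missed offline have total size at most the offline delay cost plus $\sum_i2^{-i}\le1$.

Consider any other hint $(v,s)$ counted in $\mathrm{Pen}^*$. An offline server visited the leaf of its ticket after the release, and hence during the current phase of $v$. That server has since left $T_v$. So the offline solution crossed the edge above $v$ in this phase, at cost $w_v$. The hints at $v$ in one phase have total size at most $w_v$. These hints therefore contribute at most $\mathrm{Mov}^*$. ❑

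### 3.3 Charges due to lines A3 and A4

Consider a step from $x$ to $x'$ with hint $(v,s)$. The objective in A3 is strictly convex and coercive on the polyhedron $P$, so $x'$ exists and is unique. The optimality conditions give multipliers $\mu_{u,S}\ge0$, positive only if (2) is tight at $x'$, and a number $\gamma\in[0,s]$ such that for $u\ne r$
$$w_u\ln\frac{x'_{u,i}+\delta}{x_{u,i}+\delta}=a_{u,i}-b_{u,i}-\gamma\,\mathbf 1[(u,i)=(v,1)]. \tag{3}$$
Here
$$a_{u,i}=\sum_{S\ni(u,i)}\mu_{\mathrm{parent}(u),S},\qquad b_{u,i}=\sum_{S:\,|S|\ge i}\mu_{u,S}.$$
Equation (3) is the winnowing rule, a multiplicative update with offset $\delta$. Moreover, $\gamma=s$ if $x'_{v,1}>\delta$, and $\gamma=0$ if $x'_{v,1}<\delta$. Hence
$$s\,[x'_{v,1}-\delta]_+\le\gamma x'_{v,1},\qquad \gamma(x'_{v,1}+\delta)\le2\gamma x'_{v,1}. \tag{4}$$

**Lemma 4** *At all times, $0\le x_{u,1}\le x_{u,2}\le\dots\le x_{u,N_u}\le1$ for every $u$.*

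**Proof.** The claim holds initially. Assume it for $x$, and sort the coordinates of every node in $x'$. Sorting preserves (2), and it does not increase $x'_{v,1}$. By the rearrangement inequality it does not increase $D(x'\|x)$ either. By uniqueness, $x'$ was already sorted.

We prove $x'\le1$ from the root down. Let $c$ be a child of $u$. If $x'_{c,j}>x_{c,j}$, then $a_{c,j}>0$, so $(c,j)$ lies in a tight set $S$. Comparing this equality with (2) for $S\setminus\{(c,j)\}$ gives $x'_{c,j}\le x'_{u,|S|}\le1$. ❑

Put $z_u=\sum_i(1-x_{u,i})$. Taking all coordinates of the children in (2) gives $z_u\ge\sum_{c\text{ child of }u}z_c$. Hence $0\le z_u\le z_r=k$. Let
$$W=\sum_{u\neq r}w_u,\qquad G=\big(1+\ln(2k+2)\big)(\mathrm{OPT}+1).$$

**Lemma 5** *Summed over all steps,*
$$\sum s\,[x'_{v,1}-\delta]_+\le G\qquad\text{and}\qquad\sum\sum_{u\ne r} w_u|z'_u-z_u|\le16hG+13hkW.$$

**Proof.** *Progress.* Let $y$ be the vector of the offline configuration. The vector $x'$ minimizes $D(\cdot\|x)+\gamma(\cdot)_{v,1}$ over $P$. The first-order condition in the direction of $y$ gives
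$$D(y\|x)-D(y\|x')-D(x'\|x)\ge\gamma(x'_{v,1}-y_{v,1}).$$
Initially $D(y\|x)=0$. When an offline server crosses the edge above $u$, one coordinate of $y$ changes between $0$ and $1$. This changes $D(y\|x)$ by at most $w_u\ln(1+1/\delta)=w_u\ln(2k+2)$. Summing and using Lemma 3,
$$\sum\big(\gamma x'_{v,1}+D(x'\|x)\big)\le\mathrm{Pen}^*+\ln(2k+2)\,\mathrm{Mov}^*\le G. \tag{5}$$
Together with (4), this proves the first claim.

*Light nodes.* For one step, define
$$I=\sum_{u\text{ light}}w_u\sum_i[x'_{u,i}-x_{u,i}]_+,\qquad R=\sum_{u\text{ light}}w_u\sum_i[x_{u,i}-x'_{u,i}]_+.$$
The inequality $\ln t\ge1-1/t$ and (3) give
$$I\le\sum_{u\text{ light}}\sum_i(x'_{u,i}+\delta)\,a_{u,i}=\sum_{u\ne r}\ell_u\sum_i(x'_{u,i}+\delta)(a_{u,i}-b_{u,i}).$$
To check the equality, collect the terms containing a positive $\mu_{u,S}$. Since $S$ is tight and $\ell_r=0$, its coefficient on the right is $\sum_{(c,j)\in S}(\ell_c-\ell_u)(x'_{c,j}+\delta)$. The factor $\ell_c-\ell_u$ is $1$ for light $c$ and $0$ for heavy $c$.

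Substitute (3) on the right. The quantity $w_u(x'_{u,i}+\delta)\ln\frac{x'_{u,i}+\delta}{x_{u,i}+\delta}$ equals $w_u(x'_{u,i}-x_{u,i})$ plus the $(u,i)$ term of $D(x'\|x)$. With (4) we obtain
$$I\le\sum_{u\ne r}\ell_uw_u(z_u-z'_u)+h\,D(x'\|x)+2h\gamma x'_{v,1}.$$
Over all steps, the first term telescopes to at most $hkW$. Similarly, $R-I$ telescopes to at most $kW$. By (5),
$$\sum I\le2hG+hkW,\qquad\sum R\le\sum I+kW. \tag{6}$$

*Heavy nodes.* Put $\xi_u=z_u-z'_u=\sum_i(x'_{u,i}-x_{u,i})$. For a heavy child $c$ of $u$, we claim that
$$\xi_c\le[\xi_u]_++\sum_{c'\text{ light child of }u}\ \sum_j[x_{c',j}-x'_{c',j}]_+. \tag{7}$$
Let $S^*$ be the union of the sets $S$ with $\mu_{u,S}>0$, and let $p=|S^*|$. By (3), no coordinate of $c$ outside $S^*$ increases. This proves (7) when $p=0$.

Suppose $p\ge1$. By Lemma 4, the left side of (2) at $x'$ is a convex function of $|S|$. The right side is additive in $S$. Hence a union of tight sets is tight, and $S^*$ is tight. Since $x\in P$,
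$$\sum_{(c'',j)\in S^*}(x'_{c'',j}-x_{c'',j})\le\sum_{i\le p}(x'_{u,i}-x_{u,i})\le\xi_u.$$
For the last inequality, note that if $i>p$, then $b_{u,i}=0$ and $i\ne1$, so $x_{u,i}$ does not decrease. At the root, all coordinates are fixed. Moving the terms of light children to the other side proves (7).

Let $H=\sum_{c\text{ heavy}}w_c[\xi_c]_+$. Multiply (7) by $w_c=w_u/2$ and sum over heavy nodes. Each node has at most one heavy child, so $H\le\frac12(H+I)+R$. That is, $H\le I+2R$.

Finally, the total increase of $z_u$ exceeds its total decrease by at most $k$. Therefore
$$\sum\sum_{u\ne r}w_u|\xi_u|\le2\sum(I+H)+kW\le8\sum I+5kW,$$
and (6) gives the second claim. ❑

**Lemma 6** *Line A4 can be implemented so that $\mathsf E[\mathrm{Pen}]\le3G$ and $\mathsf E[\mathrm{Mov}]\le21(16hG+13hkW)$.*

**Proof.** Let $\sigma(t)=\lfloor t\rfloor+[2(t-\lfloor t\rfloor)-1]_+$. This function is nondecreasing and $2$-Lipschitz. It is also superadditive, as one checks according to whether the two fractional parts sum to less than $1$. Put
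$$m_u=\sigma\big(z_u/(1-\delta)\big).$$
Then $m_r=\sigma(k+\frac12)=k$, and $m_u$ is at least the sum of $m_c$ over the children of $u$. Initially $m$ equals the starting server counts. In each step, $|m'_u-m_u|\le3|z'_u-z_u|$.

Lemma 11 in the appendix maintains a random configuration with $n_u\in\{\lfloor m_u\rfloor,\lceil m_u\rceil\}$ and $\mathsf E[n_u]=m_u$. Its expected movement per step is at most $7\sum_uw_u|m'_u-m_u|$. With Lemma 5, this bounds $\mathsf E[\mathrm{Mov}]$.

Since $z_v\ge1-x_{v,1}$,
$$\Pr[v\text{ is empty}]=[1-m_v]_+\le2\Big[1-\frac{z_v}{1-\delta}\Big]_+\le3[x_{v,1}-\delta]_+.$$
Lemma 5 now bounds $\mathsf E[\mathrm{Pen}]$. ❑

### 3.4 Charges due to lines A7–A9

**Lemma 7** *The total cost of the algorithm is at most $\mathrm{Mov}+10(h+1)\,\mathrm{Forced}$.*

**Proof.** Each call Visit$(u)$ is preceded by its own payments of $w_u$ into $account(u)$. So the sum of $w_u$ over all calls is at most Paid.

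Consider the round trip in A8, and let $u_0$ be the node chosen in A7. Its parent is occupied, so some server reaches that parent at cost at most $2w_{u_0}$. Every other visited node is a child of its caller, or of a node on the chain of heavy nodes descending from its caller. That chain is shorter than the weight of the caller. Thus the visited nodes and the parent of $u_0$ are joined by a tree of length at most $2\sum w_u$, where the sum is over the calls of this round. The round trip costs at most $8\sum w_u$. Altogether, line A8 costs at most $8\,\mathrm{Paid}$.

A ticket is closed either by Pay or because a server is at its leaf in that round. So every missed ticket is paid. Line A9 ensures that each request is served while $f_i\le L$. By (1), the total delay cost is at most Paid. A trip in A9 costs at most $L$, and it occurs only if all tickets of the request, of total size $L$, were paid. These trips also cost at most Paid.

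It remains to show that $\mathrm{Paid}\le(h+1)\,\mathrm{Forced}$. Let $\mathrm{Paid}_j$ and $\mathrm{Forced}_j$ count the payments to nodes with $\ell_u=j$. Line F10 pays from a node with $\ell_u=j$ to a node with $\ell_u=j+1$. Hence $\mathrm{Paid}_0=\mathrm{Forced}_0$ and $\mathrm{Paid}_{j+1}\le\mathrm{Forced}_{j+1}+\mathrm{Paid}_j$. Summing over $0\le j\le h$ completes the proof. ❑

### 3.5 A schedule in hindsight

Fix the whole run. Cut every ticket into *grains* whose size is the smallest ticket size used in the run. A grain $g$ expires in the round $end(g)$ of the ticket that contains it at that time. Its *window* is the set of rounds after its release, up to and including $end(g)$. The grain is *penalized* if the round $end(g)$ contributes to Pen. Thus the penalized grains have total size Pen.

A non-root node is *sealed* in a round if it is empty and, in addition, it is light or its parent is occupied. Round $0$ refers to the starting configuration. Two facts follow from the definition.

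- Every payment goes to a node that is sealed in that round.
- A root-to-leaf path contains at most $h+1$ sealed nodes in any round, since a sealed heavy node must be the highest empty node on the path.

A round $t$ is a *mark* of $v$

- of *type 1* if $v$ is sealed in exactly one of the rounds $t-1$ and $t$;
- of *type 2* if a phase of $v$ ends in round $t$ and $v$ is sealed in round $t$.

Let $M_1$ and $M_2$ be the sums, over all nodes $v$, of $w_v$ times the number of marks of $v$ of each type.

**Lemma 8** $M_1\le\frac32\mathrm{Mov}$ *and* $M_2\le M_1+(h+1)\,\mathrm{Pen}$.

**Proof.** A mark of type 1 requires a server to cross the edge above $v$ or, if $v$ is heavy, the edge above its parent. A crossing above $u$ is therefore charged $w_u$ by $u$, and at most $w_u/2$ by its heavy child.

Consider a phase of $v$ that ends with a mark of type 2. If it contains a mark of type 1, charge it to that mark. Otherwise $v$ is sealed in all its rounds. Each ticket added to $count(v)$ in the phase then produced a hint at a node of $T_v$, and that node was empty. These tickets have total size $w_v$ and contribute to Pen. Each ticket is charged in this way by at most $h+1$ nodes. ❑

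We now declare nodes *lit* in certain rounds, working from the root down. The root is always lit. A child $v$ of $u$ is lit in round $t$ according to the following rules.

- If $v$ is occupied, it is lit.
- If $v$ is empty but not sealed, it is lit exactly when $u$ is.
- If $v$ is sealed, it is lit exactly when, for some mark $m$ of $v$, the round $t$ is the last lit round of $u$ not after $m$ or the first lit round of $u$ not before $m$.

The parent of a lit node is lit. A *flash* of $v$ is a mark of type 1, or a round in which $v$ is both sealed and lit. Each mark creates at most two rounds of the latter kind. By Lemma 8,
$$\sum_vw_v\cdot(\text{number of flashes of }v)\le3M_1+2M_2\le8\,\mathrm{Mov}+2(h+1)\,\mathrm{Pen}. \tag{8}$$

**Lemma 9** *If a grain $g$ is not penalized, then every node on the path from the root to its leaf is lit in some round of its window.*

**Proof.** We use induction down the path. Suppose that $u$ is lit in a round $t$ of the window, and let $v$ be the next node on the path. If $v$ is not sealed in some lit round of $u$ in the window, then $v$ is lit in that round. So assume that $v$ is sealed in all such rounds, including $t$.

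Suppose that $v$ has a mark $m$ in the window. Among the lit rounds of $u$ between $m$ and $t$, inclusive, take the one closest to $m$. It lies in the window, and $v$ is lit in it by the third rule.

Suppose instead that $v$ has no mark in the window. Then $v$ is sealed throughout the window, and no phase of $v$ ends there. Hence $v\in\mathrm{New}$ in round $end(g)$, and the hint of that round is at an empty node of $T_v$. This makes $g$ penalized, a contradiction. ❑

### 3.6 Charging the forced payments

**Lemma 10** $\mathrm{Forced}\le8\,\mathrm{Mov}+(2h+3)\,\mathrm{Pen}$.

**Proof.** The calls Visit$(v)$ divide the payments into $account(v)$ into *fills*, each of size at most $w_v$. A payment that triggers a call belongs to the fill that this call ends. For a grain $g$ paid to $v$, let $pay(g)$ be the round of payment. Let $prev(g)$ be the round of the call Visit$(v)$ that precedes its fill, or $0$ if there is none. Then $prev(g)\le pay(g)\le end(g)$.

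Call $g$ *overdue* if $v$ is not lit in any round of $(pay(g),end(g)]$. Every grain paid in line A7 is overdue, because for it this interval is empty. Call an overdue grain *final* if it is penalized or if $v$ has a flash in $(prev(g),pay(g)]$.

Let $g$ be overdue and not final. The node $v$ is sealed in round $pay(g)$ and has no flash in $(prev(g),pay(g)]$. So it is sealed and not lit throughout that interval. Since $g$ is overdue,
$$v\text{ is not lit in any round of }(prev(g),end(g)]. \tag{9}$$
By Lemma 9, the window of $g$ contains a lit round of $v$. Therefore $prev(g)\ge1$, and $g$ was released before round $prev(g)$.

It follows that $g$ was open throughout the call Visit$(v)$ that precedes its fill. In particular $v$ is not a leaf, for line F5 would have closed $g$. The call spent its entire budget $w_v$ on tickets that were ahead of $g$ in the queue. Call the grains of these tickets the *batch* of the call.

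Each grain $g'$ of the batch was paid to a proper descendant $v'$ of $v$, with $pay(g')=prev(g)$ and $end(g')\le end(g)$. If $v'$ is lit, then so is $v$. Hence (9) shows that $g'$ is overdue.

The batch has size $w_v$, and the fill has size at most $w_v$. We can therefore assign to the overdue, non-final grains of the fill distinct *successors* in the batch. Each batch precedes only one fill, and no grain belongs to two batches. A grain paid in A7 belongs to no batch. So following successors from the grains paid in A7 gives disjoint chains. Each step descends in the tree, so each chain ends at a final grain. Thus Forced is at most the total size of the final grains.

The penalized grains have total size Pen. Every other final grain $g$, paid to a node $v$, has a flash $t$ of $v$ with $prev(g)<t\le pay(g)$. For a given flash $t$, all such grains lie in one fill: the one following the last call Visit$(v)$ made before round $t$, or the first fill if there is no such call. Each flash of $v$ therefore accounts for size at most $w_v$. Inequality (8) completes the proof. ❑

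**Proof of Theorem 1.** By Lemmas 7 and 10, in every run the cost is at most
$$\mathrm{Mov}+10(h+1)\big(8\,\mathrm{Mov}+(2h+3)\,\mathrm{Pen}\big).$$
By Lemma 6, its expectation is $O(h^2G+h^2kW)$. Since $G=O(\log k)(\mathrm{OPT}+1)$ and $W$ depends only on the tree, the theorem follows. ❑

## Appendix

## A Rounding on a halving tree

Attach an extra leaf to every internal node by an edge of length $0$. It holds the servers that rest at that node. A *count vector* assigns a nonnegative number to each node, with $k$ at the root, so that the number at each internal node is the sum of the numbers at its children. The vector $m$ of Lemma 6 extends uniquely to a count vector. Configurations are the integral count vectors, and moving from $n$ to $n'$ costs $\sum_uw_u|n_u-n'_u|$, where extra leaves have weight $0$.

We represent a random configuration by a step function of $\omega\in[0,1)$. The algorithm draws $\omega$ uniformly, once. The configuration is *balanced for $m$* if $n_u\in\{\lfloor m_u\rfloor,\lceil m_u\rceil\}$ and $\mathsf E[n_u]=m_u$ for all $u$.

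**Lemma 11** *Given a random configuration balanced for $m$ and another count vector $m'$, one can construct a random configuration balanced for $m'$ at expected movement cost at most $7\sum_uw_u|m_u-m'_u|$.*

**Proof.** Decompose $m'-m$ into transfers between leaves, so that no edge is used in both directions. Subdivide the transfers so that, during each one, every $m_u$ stays in an interval $[j_u,j_u+1]$ with $j_u$ an integer. It suffices to carry out a transfer of $\varepsilon$ from a leaf $a$ to a leaf $b$ at expected cost at most $7\varepsilon\,d_T(a,b)$.

Consider the nodes of the $a$–$b$ path other than its top node. For each such node $u$ on the side of $b$, raise $n_u$ from $j_u$ to $j_u+1$ on an event of probability $\varepsilon$. On the side of $a$, lower $n_u$ from $j_u+1$ to $j_u$ on an event of probability $\varepsilon$. Such events exist by the choice of $j_u$. All counts now have the required range and mean, and the expected cost so far is $\varepsilon\,d_T(a,b)$.

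The sum condition may now fail at the internal nodes of the path. We repair them from the bottom up. At such a node $u$, the sum over the children minus $n_u$ takes values in $\{-1,0,1\}$ and has mean zero. It equals $1$ with probability at most $\varepsilon$. Pair the outcomes $\omega'$ with value $1$ with the outcomes $\omega$ with value $-1$, preserving measure.

The children of $u$ sum to at least $j_u+1$ in $\omega'$ and to at most $j_u$ in $\omega$. So some child has a larger count in $\omega'$, necessarily larger by exactly one. The sum conditions hold below $u$, so we can continue from this child down to a leaf through nodes with the same property. Exchange the counts of these nodes between $\omega$ and $\omega'$. This preserves the distribution of every count and all sum conditions below $u$, and it repairs $u$. It costs at most $w_u$ in each outcome, and hence at most $2\varepsilon w_u$ in expectation.

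The weights of the internal path nodes other than the top sum to at most $d_T(a,b)$. The top node has weight at most $2d_T(a,b)$, because at least one of its two children on the path is not an extra leaf. The total expected cost is at most $(1+2+4)\,\varepsilon\,d_T(a,b)$. ❑
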